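\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\title{Rectifiability of the Singular Strata of K\"ahler and Riemannian Metric Flows}
\author{Claude}
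\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that each singular stratum $\cS^k$ of a noncollapsed $\mathbb F$-limit of Ricci flows is parabolically $k$-rectifiable, in every dimension. In the K\"ahler case, $\cS^{2j+1}$ is therefore $2j$-rectifiable. We prove sharp covering estimates for all quantitative strata in a time slice, and for the top two strata in spacetime. As a consequence, $\int_M|Rm|\,dg_t$ stays bounded up to a finite singular time on any closed manifold. The main tool is a splitting estimate which is linear in the entropy drop, obtained by integrating against the harmonic mean of two conjugate heat kernels.
\end{abstract}

\section{Introduction}

Let $X$ be a noncollapsed Gromov--Hausdorff limit of manifolds with a lower Ricci curvature bound, and let $\cS^k$ be the set of points where no tangent cone splits off $\R^{k+1}$. The structure of these sets was found in three steps. Cheeger and Colding \cite{CC} proved $\dim\cS^k\le k$. Cheeger, Colding and Tian \cite{CCT} showed that $\cS^{2j+1}=\cS^{2j}$ for K\"ahler limits. Cheeger, Jiang and Naber \cite{CJN} then proved that $\cS^k$ is $k$-rectifiable, with sharp volume estimates for its quantitative version.

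For Ricci flow, the first step is due to Bamler \cite{Bam1,Bam2,Bam3} and the second to Hallgren and Jian \cite{HJ}. This paper concerns the third. Let $(M_i^n,(g_{i,t})_{t\in(-T_i,0]})$ be closed Ricci flows of \emph{real} dimension $n\ge 2$, with base points at time $0$ whose Nash entropy at a fixed scale is uniformly bounded below. Let $\cX$ be an $\mathbb F$-limit, with singular strata $\cS^0\subseteq\dots\subseteq\cS^{n-2}=\cS$. It carries a parabolic distance $d$, recalled in Section 2, with Hausdorff measures $\cH^k$. We write $t_x$ for the time of a point $x$.

Following Fang and Li \cite{FL2}, we call a subset of $\cX$ \emph{parabolically $k$-rectifiable} if, for every $\eta>0$, it is covered up to an $\cH^k$-null set by countably many sets of the following two kinds. A \emph{horizontal} set has a bi-Lipschitz embedding in $\R^k$ and satisfies $|t_x-t_{x'}|\le\eta\, d^2(x,x')$. A \emph{vertical} set has a time-preserving bi-Lipschitz embedding in $\R^{k-2}\times\R$ with the parabolic metric.

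\begin{thm}\label{thm1}
For $0\le k\le n-2$, the stratum $\cS^k$ is parabolically $k$-rectifiable, and at $\cH^k$-almost every point of $\cS^k$ every tangent flow is $k$-symmetric. If the flows are K\"ahler, then $\cS^{2j+1}$ is parabolically $2j$-rectifiable, and at $\cH^{2j}$-almost every point of it every tangent flow is $2j$-symmetric.
\end{thm}

The quantitative statements are formulated for smooth flows. We assume that $(M^n,(g_t)_{t\in I})$ is a closed Ricci flow and $x_*\in M\times I$ satisfies
\begin{equation}\label{standing}
[t_{x_*}-100,t_{x_*}]\subseteq I,\qquad \cN_{x_*}(1)\ge-Y .
\end{equation}
Let $\bB$ be the unit $d$-ball about $x_*$, let $M_t=M\times\{t\}$, and let $\cov_r(E)$ be the least number of $d$-balls of radius $r$ which cover $E$.

\begin{thm}\label{thm2}
For $0\le k\le n-2$ and $\epsilon\in(0,\frac12)$ there is $C=C(n,Y,\epsilon)$ such that for all $r\in(0,\epsilon)$:
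\begin{itemize}
\item[(a)] $\cov_r(\cS^{\epsilon,k}_{r,\epsilon}\cap\bB\cap M_t)\le Cr^{-k}$ for every $t$;
\item[(b)] $\cov_r(\cS^{\epsilon,k}_{r,\epsilon}\cap\bB)\le Cr^{-k}$ if $k\ge n-3$;
\item[(c)] $\cov_r(\cS^{\epsilon,k}_{r,\epsilon}\cap\bB)\le Cr^{-k}|\log r|^C$ for every $k$.
\end{itemize}
For K\"ahler--Ricci flows, $r^{-k}$ can be replaced by $r^{-2\lfloor k/2\rfloor}$ in (a) and (c).
\end{thm}

\begin{thm}\label{thm3}
The curvature radius satisfies, for all $t$ and all $r>0$,
\[
\int_{\bB\cap M_t}r_{Rm}^{-2}\,dg_t\le C(n,Y),\qquad \big|\{r_{Rm}<r\}\cap\bB\big|\le C(n,Y)\,r^4,
\]
where $|\cdot|$ is spacetime volume. In particular, every closed Ricci flow on $[0,T)$ with $T<\infty$ satisfies $\sup_{t<T}\int_M|Rm|\,dg_t<\infty$.
\end{thm}

Both exponents in Theorem \ref{thm3} are optimal, as the product of a shrinking $\mathbb{CP}^1$ with a flat torus shows.

\begin{cor}\label{cor4}
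The singular set of $\cX$ has locally finite $\cH^{n-2}$-measure, and the tangent flow is unique at $\cH^{n-2}$-almost every singular point.
\end{cor}

The parity theorem of \cite{HJ}, combined with \cite{Bam3}, gives $\dim\cS^{2j+1}\le 2j$ and the covering bound $Cr^{-2j-\epsilon}$. The closest earlier work beyond this is that of Fang and Li \cite{FL2}. In real dimension four they proved rectifiability of the strata, the sharp bounds for $k=1,2$, and the $L^1$ curvature bound. Fluck \cite{Flu} recently gave another proof of the $r^4$ estimate for K\"ahler surfaces. In higher dimensions, rectifiability was known for cylindrical and generalized cylindrical singularities \cite{FL2,FL3}. The $L^1$ bound was known under a Type I assumption, by Gianniotis and Leskas \cite{GL}, and in general there were $L^{1-\epsilon}$ bounds \cite{FL1}. Fang and Li conjectured that the part of the top stratum modeled on flat cones is vertically rectifiable in all dimensions, with almost everywhere unique backward tangent flows \cite[Section 1]{FL2}. Theorem \ref{thm1} and Corollary \ref{cor4} prove this in the setting of $\mathbb F$-limits.

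We have not been able to remove the logarithm from Theorem \ref{thm2}(c), even in the K\"ahler case. Remark \ref{logrem} explains where it comes from.

The overall plan is that of \cite{CJN}. If $f_0,f_1$ are two soliton potentials with the same singular time, then $\nabla(f_0-f_1)$ is parallel. If they are only almost potentials, one wants the Hessian energy of a splitting map to be bounded \emph{linearly} by the drop in entropy, since that drop is summable over scales. The difficulty is that the two soliton equations hold with respect to two different heat kernels, whose ratio is unbounded. Gianniotis \cite{Gia} obtained a sharp splitting estimate for Type I flows. In general, Fang and Li obtain the square root of the entropy drop, which they sum near cylinders using a \L ojasiewicz inequality. We proceed as follows.
\begin{itemize}
\item The harmonic mean of two conjugate heat kernels is a conjugate supersolution. Its defect absorbs exactly the error caused by changing kernels, which gives a linear estimate with respect to this weight.
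\item If a point is surrounded by almost selfsimilar points, its kernel is dominated by such harmonic means plus a small multiple of the neighboring kernels, off a set whose measure is again linearly controlled.
\item We integrate the resulting inequality against Lebesgue measure on the target of the splitting map. The neighboring terms are absorbed, and the scales at which a point is not surrounded satisfy a Carleson condition. This is a stopping time argument in the spirit of \cite{DS}, and it needs no Ahlfors regularity.
\item An induction on the entropy, as in \cite{NV,CJN}, finishes the proof.
\end{itemize}

Section 2 collects known estimates. Section 3 contains qualitative results about almost selfsimilar points, and Section 4 the linear splitting estimate. The covering argument is in Section 5, and the main theorems are proved in Section 6.

\section{Preliminaries and Notation}

We work with a flow satisfying \eqref{standing}, and fix $k$ and $\epsilon$. All base points lie within $d$-distance $2$ of $x_*$, and all scales are at most $1$. Constants $C,c$ may depend on $n,Y,\epsilon$. Other dependences are indicated.

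For $x\in M\times I$, put $\tau_x=t_x-t$ and
\begin{gather*}
u_x=K(x;\cdot)=(4\pi\tau_x)^{-n/2}e^{-f_x},\qquad d\nu_x=u_x\,dg_t,\qquad Z_x=\tau_x\,df_x,\\
S_x=\tau_x(Rc+\nabla^2f_x)-\tfrac12g,\qquad w_x=\tau_x(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n .
\end{gather*}
Let $\cW_x(\tau)=\int w_x\,d\nu_{x;t_x-\tau}$, so that $\cN_x(\tau)=\tau^{-1}\int_0^\tau\cW_x$. Perelman \cite{Per} proved that $w_x\le0$ and
\begin{equation}\label{entropy}
\cW_x(a)-\cW_x(b)=2\int_{a\le\tau_x\le b}\int_M\tau_x^{-1}|S_x|^2\,d\nu_x\,dt .
\end{equation}
Write $\square=\partial_t-\Delta$, $\square^*=-\partial_t-\Delta+R$, and $\dv_fT=\dv T-T(\nabla f)$. Direct computation gives, omitting the index $x$,
\begin{gather}
\nabla Z=S+\tfrac12g-\tau Rc,\qquad \square(\tau f)=-w-\tfrac n2,\qquad dw=2\dv_fS,\label{id1}\\
|Z|^2=\tau(f-w+2\tr S)-\tau^2R,\qquad \tau\dv_fRc=d\tr S-\dv S.\label{id2}
\end{gather}
Any function $v$ satisfies $\square|dv|^2=-2|\nabla^2v|^2+2\langle dv,d\square v\rangle$. We call $v$ \emph{caloric} if $\square v=0$. For caloric $v,v'$, the function $|dv|$ is a subsolution, and
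\begin{equation}\label{gram}
\frac d{dt}\int\langle dv,dv'\rangle\,d\nu_x=-2\int\langle\nabla^2v,\nabla^2v'\rangle\,d\nu_x .
\end{equation}
For a compact time interval $J$, we write $L^p(J,\nu_x)$ for $L^p(M\times J,d\nu_x\,dt)$.

The parabolic distance is a variant of the one in \cite{FL1}. With $T=\max\{t_x,t_{x'}\}$, set
\[
d(x,x')=\inf\big\{r>0:\ r^2\ge|t_x-t_{x'}|,\ d_{W_1}(\nu_{x;T-r^2},\nu_{x';T-r^2})\le r\big\}.
\]
The $W_1$-distance between conjugate heat flows is nondecreasing in time, so $d$ satisfies the triangle inequality. Its balls are comparable to Bamler's $P^*$-neighborhoods. The same formula defines $d$ on $\cX$, where we identify points at distance zero.

We use the following known estimates. Recall that an $H_n$-center of $x$ at time $t$ is a point $z\in M$ with $\int d_t^2(z,\cdot)\,d\nu_{x;t}\le H_n\tau_x$, and that such points exist.
\begin{itemize}
\item[(F1)] A $d$-ball of radius $r$ is covered by $C$ balls of radius $r/2$, and meets each time slice in volume at most $Cr^n$. Also $\cW_x(1)\ge-C$ and $R\ge-C$ \cite[Theorems 9.8, 9.11, Corollary 5.11]{Bam1}.
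\item[(F2)] If $z$ is an $H_n$-center of $x$, then $\int e^{c\,d_t^2(z,\cdot)/\tau}d\nu_x\le C$ and $f_x\ge d_t^2(z,\cdot)/(9\tau)-C$ \cite[Theorems 3.14, 7.2]{Bam1}.
\item[(F3)] The measure $\nu_x$ satisfies the Poincar\'e inequality $\operatorname{Var}(\phi)\le2\tau\int|\nabla\phi|^2d\nu_x$, its $L^1$ analogue with constant $C\sqrt\tau$, and the Gaussian log-Sobolev inequality. For a nonnegative subsolution, the $L^p(\nu_x)$ norm at $\tau_1$ is at most the $L^2(\nu_x)$ norm at $\tau_2$ if $\tau_2\ge(p-1)\tau_1$ and $p\ge2$ (hypercontractivity). See \cite{HN} and \cite[Theorems 11.1, 12.1]{Bam1}.
\item[(F4)] $\int(|\nabla f_x|^2+R)\,d\nu_x\le n/(2\tau)$ \cite[Proposition 5.13]{Bam1}, and $\frac d{dt}\int R\,d\nu_x=2\int|Rc|^2d\nu_x$.
\item[(F5)] There is a small $\alpha(n)>0$ such that $\int e^{10\alpha f_x}d\nu_x\le C$ at each time, and
\[
\int_{a\le\tau\le b}\int\big(\tau|Rc|^2+\tau|\nabla^2f_x|^2+\tau|\nabla f_x|^4\big)e^{10\alpha f_x}d\nu_x\,dt\le C(b/a)
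\]
\cite[Propositions 6.2, 6.5]{Bam3}.
\end{itemize}

Two consequences will be needed. Since $w\le0$, we have $\tau(2\Delta f-|\nabla f|^2)\le C$. Multiplying by $\zeta^2$ and integrating by parts gives the Hardy inequality
\begin{equation}\label{hardy}
\int\zeta^2|\nabla f_x|^2d\nu_x\le C\int\big(|\nabla\zeta|^2+\tau^{-1}\zeta^2\big)d\nu_x .
\end{equation}
By \cite{OV}, the log-Sobolev inequality gives $d_{W_1}(\nu_x,\nu_{x'})\le2\tau_x\|df_x-df_{x'}\|_{L^2(\nu_{x'})}$ at each time. With (F4), this yields
\begin{equation}\label{transport}
d_{W_1}(\nu_x,\nu_{x'})\le2\|Z_x-Z_{x'}\|_{L^2(\nu_{x'})}+C|t_x-t_{x'}|\tau_{x'}^{-1/2}.
\end{equation}

The next lemma is a version of \cite[Proposition 8.1]{Bam3}. We include the argument because $\gamma_0$ must be independent of $D$.

\begin{lem}\label{compare}
There is $\gamma_0>0$ with the following property. Let $t<t^*\le\min\{t_x,t_{x'}\}$ and $\tau^*=t^*-t$. Suppose $t_{x'}-t^*\le\gamma_0\tau^*$, $t_x-t^*\le D\tau^*$, and $d_{W_1}(\nu_{x;t^*},\nu_{x';t^*})\le D\sqrt{\tau^*}$. Then at time $t$, with $C=C(D)$,
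\begin{equation}\label{dom}
u_{x'}\le Ce^{\alpha f_x}u_x .
\end{equation}
In particular, there is $\gamma>0$ such that \eqref{dom} holds whenever $d(x,x')\le10\gamma\sqrt{\tau_x}$.
\end{lem}

\begin{proof}
Rescale so that $\tau^*=1$. Fix $p\in M$, and put $\phi=K(\cdot,t^*;p,t)$. By \cite[Theorems 5.9, 7.5]{Bam1}, the function $\cN^*=\cN_{(\cdot,t^*)}(1)$ is $C$-Lipschitz, and $F=\log(C_0e^{-\cN^*}/\phi)\ge0$ satisfies $|\nabla F|\le C\sqrt{F+1}$. Hence $F(z')\ge(1-\alpha)F(z)-C-Cd_{t^*}^2(z,z')$.

Since $\int\phi\,d\nu_{x;t^*}=u_x(p,t)$, there is $z$ within distance $C(D)$ of an $H_n$-center of $x$ with $\phi(z)\le2u_x(p,t)$. Then $\cN^*(z)\ge-C(D)$, so
\[
\phi(z')\le C(D)\,u_x(p,t)^{1-\alpha}\exp\big(Cd_{t^*}^2(z,z')\big).
\]
Integrate in $z'$ against $\nu_{x';t^*}$, and use (F2) with $\gamma_0$ small.
\end{proof}

We will decrease $\gamma=\gamma(n,Y)$ once more in Section 4. Suppose \eqref{dom} holds on $J$, where $\tau_x$ and $\tau_{x'}$ are bounded above and below. Then also $u_{x'}^2/u_x\le Ce^{2\alpha f_{x'}}u_{x'}$. By (F5), $Rc$ and $\nabla Z_x$ are bounded in $L^2(J,\nu_{x'})$, and $Z_x$ is bounded in $L^4(J,\nu_{x'})$. By Cauchy--Schwarz, if $S_x$ or $Rc$ is small in $L^2(J,\nu_x)$, then it is small in $L^2(J,\nu_{x'})$. We use these facts without further comment.

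\begin{defn}[{\cite[Sections 5, 11]{Bam3}}]
Let $J=[t_x-\epsilon^{-1}r^2,t_x-\epsilon r^2]$. The point $x$ is
\begin{itemize}
\item \emph{$(\epsilon,r)$-selfsimilar} if $r^2R\ge-\epsilon$ on $M\times J$, and both $\int_J\int\tau^{-1}|S_x|^2d\nu_xdt$ and $\sup_J\int|w_x-\cN_x(r^2)|\,d\nu_x$ are at most $\epsilon$;
\item \emph{$(\epsilon,r)$-static} if $r^2R\ge-\epsilon$ on $M\times J$, and both $r^2\int_J\int|Rc|^2d\nu_xdt$ and $r^2\sup_J\int R\,d\nu_x$ are at most $\epsilon$;
\item \emph{$(m,\epsilon,r)$-split} if there are functions $y^1,\dots,y^m$ for which $r^{-1}\int_J\int|\square y^a|\,d\nu_xdt$ and $r^{-2}\int_J\int|\langle dy^a,dy^b\rangle-\delta_{ab}|\,d\nu_xdt$ are at most $\epsilon$ (no condition if $m\le0$);
\item \emph{$(k,\epsilon,r)$-symmetric} if it is $(\epsilon,r)$-selfsimilar, and either $(k,\epsilon,r)$-split, or $(\epsilon,r)$-static and $(k-2,\epsilon,r)$-split.
\end{itemize}
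The set $\cS^{\epsilon,k}_{r_1,r_2}$ consists of the points which are not $(k+1,\epsilon,r)$-symmetric for any $r\in(r_1,r_2)$.
\end{defn}

For $r\le\delta$, we call $x$ \emph{$(\delta,r)$-pinched} if $\cW_x(\delta r^2)-\cW_x(\delta^{-1}r^2)\le\delta$, and \emph{$(\delta,r)$-singular} if $x\in\cS^{\epsilon,k}_{\sqrt\delta r,\,r/\sqrt\delta}$. In proofs we rescale $r$ to $1$. The condition $r\le\delta$ then makes $R$ almost nonnegative on a long time interval.

\begin{prop}\label{known}
\begin{itemize}
\item[(a)] If $\delta\le\bar\delta(\eta)$, a $(\delta,r)$-pinched point is $(\eta,r')$-selfsimilar for all $r'\in[\eta r,r/\eta]$ \cite[Proposition 7.1]{Bam3}.
\item[(b)] There is $\epsilon_0(n,Y)>0$ such that an $(n-1,\epsilon_0,r)$-symmetric point with $r\le\epsilon_0$ has $r_{Rm}\ge\epsilon_0r$ \cite[Proposition 12.1 and Sections 16, 17]{Bam3}.
\item[(c)] For K\"ahler--Ricci flows, $\cS^{\epsilon,2j+1}_{r,\epsilon}\subseteq\cS^{\epsilon',2j}_{r,\epsilon'}$ for some $\epsilon'(n,Y,\epsilon)>0$ and all $r<\epsilon'$. This is \cite[Proposition 5.5]{HJ} combined with \cite[Proposition 12.1]{Bam3}.
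\end{itemize}
\end{prop}

\section{Charts at Almost Selfsimilar Points}

Most arguments in this section are by contradiction. We therefore consider sequences of flows and points, suppress the index, and pass to subsequences freely. We normalize $t_x=0$. Lemmas \ref{far} and \ref{ricci} and Proposition \ref{thick} are variants of the distance expansion, almost static and cone splitting results in \cite[Sections 9, 10]{Bam3}.

\begin{lem}\label{far}
Suppose $x$ is $(\delta_i,1)$-pinched with $\delta_i\to0$, $d(x,x')\le D$, and $t_{x'}\to t_\infty$. Let $J\subset(-\infty,\min\{0,t_\infty\})$ be compact. For large $i$ and $t\in J$, at least half of the mass of $\nu_{x';t}$ lies within distance $C(J,D)$ of an $H_n$-center of $x$. If $t_\infty\le0$, then \eqref{dom} holds on $J$ with $C=C(J,D)$.
\end{lem}

\begin{proof}
Put $q=\tau_xf_x$. Enlarge $J$ so that the last assertion of Lemma \ref{compare} applies at its left endpoint. At that time, $\nu_{x'}(q\le L)\ge\frac9{10}$ for large $L$.

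On $\{q\le2L\}$ we have $u_{x'}\le C(L,J)u_x$, because $u_{x'}$ is bounded above and $u_x$ is bounded below. By \eqref{id1}, \eqref{id2} and Proposition \ref{known}(a), on this set $|\square q|\le C$ and $|\nabla q|^2\le2L+C$, up to errors tending to zero in $L^1(J,\nu_{x'})$. Here $C$ is independent of $L$.

Let $\phi$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
\[
\frac d{dt}\int\phi(q/L)\,d\nu_{x'}=\int\big(L^{-1}\phi'\,\square q-L^{-2}\phi''|\nabla q|^2\big)d\nu_{x'},
\]
so this integral changes by at most $C/L+o(1)$ over $J$. For large $L$ we obtain $\nu_{x'}(q\le2L)\ge\frac12$ on $J$, and (F2) gives the first claim. It follows that $d_{W_1}(\nu_x,\nu_{x'})$ is bounded on every such interval. The second claim follows from Lemma \ref{compare} with $t^*$ close to $t_\infty$.
\end{proof}

\begin{lem}\label{ricci}
Suppose $u_x\le Ce^{\alpha f_{x'}}u_{x'}$ and $C^{-1}\le\tau_x,\tau_{x'}\le C$ on $J$. Then
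\[
|t_x-t_{x'}|\,\|Rc\|^2_{L^2(J,\nu_x)}\le C'\big(\|S_x\|_{L^2(J,\nu_x)}+\|S_{x'}\|_{L^2(J,\nu_{x'})}\big).
\]
\end{lem}

\begin{proof}
Let $V=Z_x-Z_{x'}$, so that $(t_{x'}-t_x)Rc=\nabla V-S_x+S_{x'}$. Pair this with $Rc$ and integrate against $d\nu_x\,dt$. The $S_x$ term is bounded by Cauchy--Schwarz. So is the $S_{x'}$ term, since $\int_J\int|Rc|^2u_x^2/u_{x'}\le C$. By \eqref{id2} and two integrations by parts,
\[
\tau_x\Big|\int\langle Rc,\nabla V\rangle\,d\nu_x\Big|=\Big|\int\langle d\tr S_x-\dv S_x,V\rangle\,d\nu_x\Big|\le C\int|S_x|\big(|\nabla V|+|V||\nabla f_x|\big)d\nu_x .
\]
The last factor is bounded in $L^2(J,\nu_x)$.
\end{proof}

\begin{defn}
Let $\iota\in\{0,1\}$ with $m:=k-2\iota\ge0$. A \emph{chart of type $\iota$} is a caloric map $y=(y^1,\dots,y^m)$, defined from some time on, with $|dy^a|\le2$ everywhere.

If $\iota=0$, put $\Phi=y$ and $\bP=\R^k$. If $\iota=1$, put $\Phi=(y,t)$ and $\bP=\R^m\times\R$, with $|(p,t)|=\max\{|p|,|t|^{1/2}\}$ and $r\cdot(p,t)=(rp,r^2t)$. Define
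\[
G_x^{ab}=\int\langle dy^a,dy^b\rangle\,d\nu_x,\qquad e_x[a,b]=\int_{a\le\tau_x\le b}\int\big(|\nabla^2y|^2+\iota\,\tau_x|Rc|^2\big)d\nu_x\,dt .
\]
The chart is \emph{$\eta$-good at $x$ on $[a,b]$} if $e_x[a,b]\le\eta$, and $|G_x-I|\le\eta$ in operator norm for $\tau_x\in[a,b]$.
\end{defn}

In both cases, a ball of radius $r$ in $\bP$ has Lebesgue measure $cr^k$. The map $\Phi$ is $C$-Lipschitz for $d$, because $y(x)=\int y\,d\nu_x$.

\begin{lem}\label{replace}
Suppose $x$ is $(\delta_i,1)$-pinched with $\delta_i\to0$, and $d(x,x')\le D$. Let $t_1\le\min\{0,\lim t_{x'}\}$, and suppose \eqref{dom} holds uniformly on each compact $J\subset(-\infty,t_1)$. Then the following hold on all such $J$.
\begin{itemize}
\item[(a)] There are caloric functions $\hat q$ with $\sup_J\|Z_x-d\hat q\|_{L^2(\nu_{x'})}\to0$ and $\nabla Z_x-\nabla^2\hat q\to0$ in $L^2(J,\nu_{x'})$.
\item[(b)] Let $y$ be charts with $e_x[a,b]\to0$ for all $0<a<b$. Then $G_x$ and $G_{x'}$ converge to the same constant matrix, and $\nabla^2y\to0$ in $L^2(J,\nu_{x'})$. Moreover, in $L^1(J)$,
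\[
\int\langle Z_{x'},dy\rangle\,d\nu_{x'}\to0,\qquad 2\int\langle Z_x,dy\rangle\,d\nu_{x'}-\big(y(x')-y(x)\big)\to0 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Choose a time before $J$ at which $\|Z_x\|_{L^4(\nu_{x'})}$ is bounded, and let $\hat q=\tau_xf_x$ at that time. Then $U=Z_x-d\hat q$ is bounded in $L^4(J,\nu_{x'})$. By \eqref{id1},
\[
\frac d{dt}\int|U|^2d\nu_{x'}=-2\int|\nabla U|^2d\nu_{x'}+4\int\langle S_x,\nabla U+d(f_x-f_{x'})\otimes U\rangle\,d\nu_{x'} .
\]
Since $S_x\to0$ in $L^2(J,\nu_{x'})$, the claim follows from H\"older's inequality. A diagonal argument treats all $J$ at once.

(b) By \eqref{gram} and the Poincar\'e inequality, the bounded functions $\langle dy^a,dy^b\rangle$ converge to constants in $L^1(J,\nu_x)$, hence in $L^1(J,\nu_{x'})$. By \eqref{gram} again, $\nabla^2y\to0$ in $L^2(J,\nu_{x'})$. The first limit follows, since its left side is $\tau_{x'}\int\Delta y\,d\nu_{x'}$.

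For the second, consider the nonnegative bilinear form
\[
Q(\phi,\phi')=2\tau_x\int\langle d\phi,d\phi'\rangle\,d\nu_x-\operatorname{Cov}_{\nu_x}(\phi,\phi').
\]
We have $Q(y^a,y^a)\to0$, because $\operatorname{Var}_{\nu_{x;t}}(y^a)=2\int_t^0G_x^{aa}$. For $\phi=u_{x'}/u_x$, the integral $\int_JQ(\phi,\phi)\,dt$ is bounded by (F5). Hence $Q(y,\phi)\to0$ in $L^1(J)$. Finally,
\[
Q(y,\phi)=2\int\langle Z_x,dy\rangle\,d\nu_{x'}-2\tau_x\int\Delta y\,d\nu_{x'}-\big(y(x')-y(x)\big).\qedhere
\]
\end{proof}

Fix a power $\Gamma$ of $4$ with $\Gamma\ge20\epsilon^{-2}$, and put $r_\epsilon=\sqrt{2/\epsilon}$. The next lemma is stated at scale $1$, for a flow rescaled from a sufficiently small scale.

\begin{lem}\label{gap}
There is $c_0>0$ such that the following hold, where $J=[-\Gamma,-1]$, $d(z,x)\le\gamma$, and $c_1=c_0/10$.
\begin{itemize}
\item[(a)] If the Gram matrix of $l$ caloric functions with respect to $\nu_z$ is within $c_0$ of $I$ on $J$, then $x$ is $(l,\epsilon,r_\epsilon)$-split. If $\|Rc\|^2_{L^2(J,\nu_x)}\le c_0$, then $x$ is $(\epsilon,r_\epsilon)$-static.
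\item[(b)] Suppose $x$ is $(\epsilon,r_\epsilon)$-selfsimilar but not $(k+1,\epsilon,r_\epsilon)$-symmetric. Let $y$ be a chart with $G_z\ge\frac14I$ on $J$ and $\|\nabla^2y\|^2_{L^2(J,\nu_z)}\le c_1$. If $\iota=1$, assume $x$ is $(\epsilon,r_\epsilon)$-static. For caloric $v$, set
\[
\mathfrak d(t)=\min_{b\in\R^m}\|dv-b\cdot dy\|_{L^2(\nu_{z;t})},
\]
and let $b_0$ be the minimizer at time $-\Gamma$. Then
\[
c_1\mathfrak d(-\Gamma)^2\le\|\nabla^2(v-b_0\cdot y)\|^2_{L^2(J,\nu_z)},\qquad \mathfrak d(-1)^2\le(1-2c_1)\,\mathfrak d(-\Gamma)^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Call the functions $v^a$. By \eqref{gram} and the $L^1$ Poincar\'e inequality, $\langle dv^a,dv^b\rangle-\delta_{ab}$ has norm at most $C\sqrt{c_0}$ in $L^1(J,\nu_z)$. By hypercontractivity, it is bounded in $L^4(\nu_z)$ for $t\in[-2\epsilon^{-2},-2]$. On this interval it is therefore small in $L^2(\nu_z)$, and hence in $L^1(\nu_x)$ by Lemma \ref{compare}. For the second claim, $\int R\,d\nu_x$ is small at some time in $[-2,-1]$, hence at all earlier times by (F4).

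(b) Suppose the first inequality fails, and orthonormalize $y^1,\dots,y^m,v-b_0\cdot y$ at time $-\Gamma$. By \eqref{gram}, the resulting Gram matrix stays within $2(4c_1+c_1)=c_0$ of $I$. Then $x$ is $(m+1,\epsilon,r_\epsilon)$-split, which is a contradiction. The second inequality follows from the first and \eqref{gram}.
\end{proof}

\begin{prop}\label{thick}
Let $\rho\le\bar\rho$, $\eta>0$ and $\delta\le\bar\delta(\rho,\eta)$. Suppose $x$ is $(\delta,r)$-pinched and $(\delta,r)$-singular. Suppose the closed ball $\bar B(x,\gamma r)$ contains more than $\rho^{\frac12-k}$ points which are $(\delta,r)$-pinched and at mutual distance at least $\rho r$.
\begin{itemize}
\item[(a)] There is a chart which is $\eta$-good on $[r^2/2,r^2/\eta]$ at every point of $\bar B(x,\gamma r)$. If all the given points have time $t_x$, it can be taken of type $0$.
\item[(b)] There is $\eta'=\eta'(\eta)>0$ such that any chart which is defined for $\tau_x\le r^2/\eta'$ and is $c_0$-good at $x$ on $[4r^2,4\Gamma r^2]$ satisfies $e_x[r^2,4r^2]\le\eta$.
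\end{itemize}
\end{prop}

\begin{proof}
(a) Let $r=1$ and $\delta\to0$. Keep a fixed number $N>\rho^{1/2-k}$ of the points $x_a$, with times $t_a$, and put $V_a=2(Z_x-Z_{x_a})$. For $t\le-\frac14$, the inequality \eqref{dom} holds between any two points of $\bar B(x,\gamma)$. Lemma \ref{ricci} gives $t_aRc\to0$, so $\nabla V_a\to0$ in $L^2(J,\nu_x)$ for compact $J\subset(-\infty,-\frac14)$.

By Lemma \ref{replace}(a), $V_a$ is asymptotic to the differential of a caloric function whose Hessian tends to zero. So $\langle V_a,V_b\rangle$ converges in $L^1(J,\nu_x)$ to a constant $\langle\mathbf v_a,\mathbf v_b\rangle$. Here the vectors $\mathbf v_a$ span some $\R^l$ with $l\le n$, and $|\mathbf v_a|\le C$.

Suppose $t_a\le t_b$. By Lemma \ref{far}, the same argument applies with $x_a$ in place of $x$, on all compact intervals before $\lim t_a$. Thus $\|V_a-V_b\|_{L^2(\nu_{x_a})}$ converges to a constant on all these intervals. Comparing on $[-2,-1]$ shows that the constant is $|\mathbf v_a-\mathbf v_b|$. If $t_b-t_a\le d^2(x_a,x_b)/8$, apply \eqref{transport} at time $t_b-d^2(x_a,x_b)/4$, where the $W_1$-distance exceeds $d(x_a,x_b)/2$. In either case,
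\[
\rho\le d(x_a,x_b)\le C\big(|\mathbf v_a-\mathbf v_b|+|t_a-t_b|^{1/2}\big)+o(1).
\]
If all $t_a\to0$, then $N\le(C/\rho)^l$, so $l\ge k$ for small $\rho$, and we take $\iota=0$. Otherwise $Rc\to0$ and $N\le(C/\rho)^{l+2}$, so $l\ge k-2$, and we take $\iota=1$. In the latter case $k\ge2$, since $x$ is singular. Linear combinations now give caloric $y^1,\dots,y^m$ with $\langle dy^a,dy^b\rangle\to\delta_{ab}$ in $L^1(J,\nu_x)$.

It remains to arrange the gradient bound. Fix a time $t_2<-2/\eta$. The subsolution $(|dy^a|-1)_+$ tends to zero in $L^2(\nu_x)$ at times $2t_2$ and $t_2$. By Lemma \ref{compare} with $t^*=t_2$, it tends to zero uniformly at time $t_2$ on bounded balls about an $H_n$-center of $x$. So $y^a(\cdot,t_2)$ is $2$-Lipschitz on such balls with radii tending to infinity.

Replace $y^a(\cdot,t_2)$ by a $2$-Lipschitz extension from these balls, and solve the heat equation. This changes $dy^a$ by $o(1)$ in $L^2(\nu_x)$. The new functions $\langle dy^a,dy^b\rangle$ are bounded and converge to $\delta_{ab}$ in measure. By \eqref{dom} and \eqref{gram}, the chart is eventually $\eta$-good at every point of $\bar B(x,\gamma)$.

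(b) Let $\tilde y$ be the given chart, and let $y$ be the chart from (a) with $\eta'$ in place of $\eta$. If their types differed, Lemma \ref{gap}(a) would make $x$ both static and $k$-split at scale $2r_\epsilon r$. So the types agree.

Apply Lemma \ref{gap}(b), with $z=x$ and $v=\tilde y^a$, on the consecutive ranges $\tau\in[4\Gamma^jr^2,4\Gamma^{j+1}r^2]$ contained in $[4r^2,r^2/\eta']$. Initially $\mathfrak d\le2$, so at $\tau=4r^2$ we have $\mathfrak d\le C(\eta')^c$. By \eqref{gram}, the energy of $\tilde y$ on $[r^2,4r^2]$ is at most $C(\eta')^{2c}+C\eta'$.
\end{proof}

The next proposition says that a good chart separates the points of the stratum.

\begin{prop}\label{inj}
There is $\epsilon_1\in(0,c_0)$ with the following property. Let $r=d(x,x')$. Suppose $x$ is $(\epsilon_1,r)$-pinched and $(\epsilon_1,r)$-singular, and a chart is $\epsilon_1$-good at $x$ on $[\epsilon_1r^2,r^2/\epsilon_1]$. Assume one of the following.
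\begin{itemize}
\item[(I)] The point $x'$ is $(\epsilon_1,r)$-singular. In addition, $\iota=1$, or $t_{x'}\le t_x$, or $x'$ is $(\epsilon_1,r)$-pinched, or $k\ge n-3$.
\item[(II)] $\iota=0$, $k=n-2$, $\epsilon=\epsilon_0$, and $t_{x'}=t_x$.
\end{itemize}
Then $|\Phi(x)-\Phi(x')|\ge\epsilon_1r$.
\end{prop}

\begin{proof}
Suppose not. Let $r=1$, $\epsilon_1\to0$, $\Phi(x')-\Phi(x)\to0$ and $t_{x'}\to t_\infty$. If $\iota=1$, then $t_\infty=0$. If $\iota=0$, then $x$ is $k$-split and singular, so Lemma \ref{gap}(a) gives
\begin{equation}\label{nonstatic}
\|Rc\|^2_{L^2([-\Gamma,-1],\nu_x)}\ge c_0 .
\end{equation}

\emph{Step 1: the case $\iota=0$, $k\ge n-3$.} The flows based at $x$ converge to a metric soliton which splits off $\R^k$ \cite[Theorems 15.50, 15.69]{Bam3}. A singular point would produce a singular set of dimension at least $k+2>n-2$. So by \cite[Theorems 2.3, 2.5]{Bam3}, the limit is smooth and complete, and the convergence is smooth.

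The limit is not flat. Otherwise $R\to0$ in $L^1(J,\nu_x)$ by (F5), contradicting \eqref{nonstatic} by (F4). The classification of shrinkers of dimension at most three \cite{CCZ} gives $R\ge1/|t|$ on the limit. By Lemma \ref{far}, for each fixed $t<\min\{0,t_\infty\}$, half of the mass of $\nu_{x';t}$ eventually lies where $R\ge1/(2|t|)$.

If $t_\infty>0$, this contradicts (F4) for small $|t|$. In case (II), it forces $r_{Rm}(x')\to0$, since a curvature bound near $x'$ keeps most of $\nu_{x';t}$ near $x'$ for small $|t|$ \cite[Proposition 9.5]{Bam1}. Thus in case (II) too, by Proposition \ref{known}(b), $x'$ is eventually not $(k+1,\epsilon,\sigma)$-symmetric for any fixed $\sigma$.

\emph{Step 2: $t_\infty\le0$.} The only remaining way to have $t_\infty>0$ is that $\iota=0$ and $x'$ is pinched. Then Lemma \ref{far}, with the two points exchanged, and Lemma \ref{ricci} contradict \eqref{nonstatic}.

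\emph{Step 3: an extra symmetry at $x'$.} Lemmas \ref{far} and \ref{replace} now apply before time $t_\infty$. Hence $x'$ is eventually $m$-split at every fixed scale, and also static if $\iota=1$. The monotone functions $\cW_{x'}$ converge pointwise along a subsequence, so $x'$ is eventually $(\epsilon,\sigma)$-selfsimilar for each sufficiently small fixed $\sigma$. Let $\hat q$ be as in Lemma \ref{replace}(a). By \eqref{gram},
\begin{equation}\label{qenergy}
\int_{-2}^{t_{x'}}\int|\nabla^2\hat q|^2d\nu_{x'}\,dt\le C .
\end{equation}

Suppose $t_\infty<0$, so that $\iota=0$. From $\tau_xRc=\frac12g+S_x-\nabla Z_x$ and \eqref{qenergy}, we get $\limsup\|Rc\|^2_{L^2(J,\nu_{x'})}\le Ct_\infty^{-2}$ for all compact $J\subset[-2,t_\infty)$. So $x'$ is static at small scales. It is also $k$-split, which is a contradiction.

Suppose $t_\infty=0$. The Gram matrices of $(y,\hat q)$ with respect to $\nu_{x'}$ converge to a bounded monotone matrix function of $t\in[-2,0)$. Its $y$-block is $I$. Its mixed entries vanish by Lemma \ref{replace}(b), since $y(x')-y(x)\to0$. Because $d(x,x')=1$, we have $d_{W_1}(\nu_x,\nu_{x'})\ge\frac12$ for $t>-\frac15$. So \eqref{transport} and (F4) give
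\[
\|d\hat q\|_{L^2(\nu_{x';t})}\ge\tfrac14-C\sqrt{|t|}-o(1).
\]
As $t\to0$, the matrix function therefore tends to a positive definite matrix. By Lemma \ref{gap}(a), $x'$ is $(m+1)$-split at small scales. This is again a contradiction.
\end{proof}

\section{A Linear Splitting Estimate}

For points $x_a$, we abbreviate $u_{x_a}$ to $u_a$, and similarly for other quantities. Let $\chi(h)=e^h/(1+e^h)$.

\begin{lem}\label{harmonic}
Let $x_0,x_1$ be any two points. Put $\psi=u_0u_1/(u_0+u_1)$ and $V=2(Z_0-Z_1)$. Then $\square^*\psi\ge0$. For any caloric $v$, the form $U=V-dv$ satisfies
\[
\frac d{dt}\int|U|^2\psi\,dg_t+\int|\nabla U|^2\psi\,dg_t\le48\int|S_0|^2d\nu_0+48\int|S_1|^2d\nu_1 .
\]
\end{lem}

\begin{proof}
Put $h=\log(u_1/u_0)$, $\pi_0=\psi/u_0=\chi(h)$ and $\pi_1=\psi/u_1=1-\pi_0$. Then
\[
\square^*\psi=2\pi_0\pi_1|\nabla h|^2\psi,\qquad d\log\pi_0=\pi_1\,dh,\qquad d\log\pi_1=-\pi_0\,dh .
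\]
By \eqref{id1},
\[
\frac d{dt}\int|U|^2\psi=-2\int|\nabla U|^2\psi-2\int\pi_0\pi_1|\nabla h|^2|U|^2\psi-8\int\langle U,\dv_{f_0}S_0-\dv_{f_1}S_1\rangle\psi .
\]
Since $\psi=\pi_0u_0$, integration by parts turns the $S_0$ term into $8\int\langle S_0,\nabla U+\pi_1\,dh\otimes U\rangle\psi$. Its integrand is at most
\[
\tfrac12|\nabla U|^2\psi+\pi_0\pi_1|\nabla h|^2|U|^2\psi+\Big(32+16\frac{\pi_1}{\pi_0}\Big)|S_0|^2\psi ,
\]
and $\psi\le\psi/\pi_0=u_0$. The $S_1$ term is symmetric.
\end{proof}

Put $\gamma'=\epsilon_1\gamma/4$. Let $\xi_a\in\bP$, for $1\le a\le2m+2\iota$, be the points $\pm\gamma'e_j$ in the $\R^m$ factor, together with $(0,\pm\gamma'^2)$ if $\iota=1$. The following proposition is stated at scale $1$.

\begin{prop}\label{sharp}
For every $\eta>0$ there are $\kappa>0$, a power $\Lambda$ of $\Gamma$, and $C_\eta<\infty$ with the following property. Suppose $x_0$ is $(\kappa,1)$-pinched and $(\kappa,1)$-singular. Let $y$ be a chart with $e_{x_0}[\kappa,\kappa^{-1}]\le\kappa$, and $|G_{x_0}-I|\le\frac12$ on the same range. Suppose there are $(\kappa,1)$-pinched points $x_a$ with
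\[
d(x_0,x_a)\le\gamma,\qquad|\Phi(x_a)-\Phi(x_0)-\xi_a|\le\kappa .
\]
Then, with $\cP=\sum_{a\ge0}\big(\cW_{x_a}(\tfrac1{16})-\cW_{x_a}(2\Lambda)\big)$,
\[
e_{x_0}[1,4]\le C_\eta\cP+\eta\,e_{x_0}[\Lambda/\Gamma,\Lambda]+\eta\sum_{a\ge1}e_{x_a}[\tfrac14,16].
\]
\end{prop}

\begin{proof}
Let $t_{x_0}=0$, $\theta_a=t_{x_a}$ and $\Lambda=\Gamma^l$. We choose $l$ at the end, and $\kappa$ after $l$. Constants written $C$ are independent of $l$. Put
\[
J=[-\Lambda,-\Lambda/\Gamma],\qquad e_J=e_{x_0}[\Lambda/\Gamma,\Lambda],\qquad \cQ=C_\Lambda\cP+(1-2c_1)^le_J,
\]
where $C_\Lambda$ is sufficiently large. Note that $\cQ\to0$ as $\kappa\to0$. If $\iota=0$, then \eqref{nonstatic} holds at $x_0$, and Lemma \ref{ricci} gives
\begin{equation}\label{theta}
\theta_a^2\le C\cP .
\end{equation}
Let $h_a=\log(u_a/u_0)$, $\psi_a=\chi(h_a)u_0$ and $V_a=2(Z_0-Z_a)$. Then
\begin{equation}\label{gradV}
\nabla V_a=2\theta_aRc+2(S_0-S_a).
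\end{equation}
For $-\Lambda\le t\le-\frac14$, Lemma \ref{compare} bounds $\int u_0^2/u_a$ and $\int u_a^2/u_0$. Hence
\begin{equation}\label{tail}
\nu_0(|h_a|\ge L)\le Ce^{-L}.
\end{equation}

\emph{Step 1: for each $a$ there is $b_a\in\R^m$ with}
\begin{equation}\label{pair}
\sup_{[-4,-\frac14]}\int|V_a-b_a\cdot dy|^2\psi_a+\int_{-4}^{-1}\int|b_a\cdot\nabla^2y-2\iota\theta_aRc|^2\psi_a\le C\cQ .
\end{equation}
Let $v$ be caloric with $dv=V_a$ at time $-\Lambda$. By Lemma \ref{harmonic} and \eqref{entropy},
\begin{equation}\label{Uest}
\sup_{[-\Lambda,-\frac14]}\int|V_a-dv|^2\psi_a+\int_{-\Lambda}^{-1/4}\int\big(|\nabla V_a-\nabla^2v|^2+|S_0|^2+|S_a|^2\big)\psi_a\le C_\Lambda\cP .
\end{equation}

We convert this into an estimate for a true heat kernel. Since $\psi_a$ is a conjugate supersolution, for $t<t'$ we have
\begin{equation}\label{super}
\int_MK(z,t';\cdot,t)\,\psi_a(z,t')\,dg_{t'}(z)\le\psi_a(\cdot,t).
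\end{equation}
Take $t'=-\frac14$. By \eqref{tail}, the points $z$ at this time with $d(z,x_0)\le C$ and $\psi_a\ge u_0/C$ have $\nu_0$-measure at least $\frac12$. By \eqref{super} and Chebyshev's inequality, we can choose such a $z$ so that
\[
\iint\Theta\,d\nu_z\,dt\le C\iint\Theta\,\psi_a\,dg_t\,dt
\]
holds, with integrals over $[-\Lambda,-\frac14]$, for each of the three functions
\[
|V_a-dv|^2+|\nabla V_a-\nabla^2v|^2+|S_0|^2+|S_a|^2,\qquad 1_J\big(|\nabla^2y|^2+\iota|Rc|^2\big),\qquad 1_{[-2,-1]}|V_a|^2 .
\]
The corresponding $\nu_z$-integrals are at most $C_\Lambda\cP$, $Ce_J$ and $C$.

By (F4), $\|Rc\|_{L^2([-\Lambda,-1],\nu_z)}\le C$. So \eqref{gradV} and \eqref{gram} give $\|dv\|_{L^2(\nu_{z;-\Lambda})}\le C$. Using \eqref{theta} if $\iota=0$, we also get
\[
\|\nabla^2v\|^2_{L^2(J,\nu_z)}+\|\nabla^2y\|^2_{L^2(J,\nu_z)}\le C_\Lambda\cP+Ce_J .
\]

Fix $j_0\ge1$, independent of $l$, with $d(z,x_0)\le\gamma\Gamma^{j_0/2}$. For small $\kappa$, Lemma \ref{replace}(b) shows that Lemma \ref{gap}(b) applies to $z,x_0,y$ on each interval $[-\Gamma^{j+1},-\Gamma^j]$ with $j_0\le j<l$. On $J$ we have $|b_0|\le C$, so the first inequality of that lemma gives $\mathfrak d(-\Lambda)^2\le C_\Lambda\cP+Ce_J$. Iterating the second inequality gives $\mathfrak d(-\Gamma^{j_0})^2\le C\cQ$.

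Let $b_a$ be the minimizer at time $-\Gamma^{j_0}$. It is bounded. Put $U'=d(v-b_a\cdot y)$. By hypercontractivity and Lemma \ref{compare}, at time $-\Gamma^{j_0}/4$,
\[
\|U'\|^2_{L^2(\nu_0)}\le C\|U'\|^2_{L^4(\nu_z)}\le C\cQ .
\]
By \eqref{gram}, the same bound holds at all later times, and also for the spacetime integral of $|\nabla U'|^2$. Since $\psi_a\le u_0$, we obtain \eqref{pair} from \eqref{Uest}, \eqref{gradV} and \eqref{theta}.

\emph{Step 2: the vectors $b_a$ surround the origin.} Let $\kappa\to0$, and let $G$ be the limit of $G_{x_0}$. Since $\int u_a^2/\psi_a\le C$, estimate \eqref{pair} gives $V_a-b_a\cdot dy\to0$ in $L^1(\nu_a)$. Pairing with $dy$ and using Lemma \ref{replace}(b), we find
\[
Gb_a-\big(y(x_a)-y(x_0)\big)\to0 .
\]
Thus the vectors $(b_a,\iota\theta_a)$ converge to the images of the $\xi_a$ under a linear map of bounded distortion. For small $\kappa$, it follows that $|b_a|\le C(n)\gamma$, that there are $\vartheta_a\in[\frac12,2]$ with
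\begin{equation}\label{relation}
\sum_a\vartheta_a(b_a,\iota\theta_a)=0,
\end{equation}
and that pointwise
\begin{equation}\label{span}
|\nabla^2y|^2+\iota|Rc|^2\le C\sum_a|b_a\cdot\nabla^2y-2\iota\theta_aRc|^2 .
\end{equation}

\emph{Step 3: the ratios of the kernels.} We work at time $-\frac12$. We have $\tau_a\,dh_a=\frac12V_a+\theta_a\,df_0$. Define
\[
\hat h_a=\tau_a^{-1}\big(\tfrac12b_a\cdot y+\iota\theta_af_0\big)+\beta_a,\qquad\zeta_a=\chi(h_a)-\chi(\hat h_a),
\]
where the constant $\beta_a$ is chosen so that $\int\zeta_a\,d\nu_0=0$. By \eqref{pair} and \eqref{theta}, $\int|d(h_a-\hat h_a)|^2\psi_a\le C\cQ$.

Since $\chi'=\chi(1-\chi)$, we have $\chi'(h_a)^2u_0\le\psi_a$ and $|\chi'(h_a)-\chi'(\hat h_a)|\le|\zeta_a|$. Moreover, $|d\hat h_a|\le C(n)\gamma(1+|df_0|)$. By \eqref{hardy} and the Poincar\'e inequality,
\[
\int|d\zeta_a|^2d\nu_0\le C\cQ+2\int\zeta_a^2|d\hat h_a|^2d\nu_0\le C\cQ+C(n,Y)\gamma^2\int|d\zeta_a|^2d\nu_0 .
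\]
We fix $\gamma=\gamma(n,Y)$ so that the last term can be absorbed. Then
\begin{equation}\label{zeta}
\int\zeta_a^2\,d\nu_0\le C\cQ .
\end{equation}

By \eqref{relation}, the function $\sum_a\vartheta_a\tau_a\hat h_a$ is constant. This constant is bounded, because \eqref{tail} and \eqref{zeta} provide a point where all the $\hat h_a$ are bounded. Consequently, for every $L'\ge1$ there are $L$ and $\omega>0$, independent of $l$, such that at any point
\begin{equation}\label{implication}
\max_ah_a\le L'\ \text{ and }\ \max_a|\zeta_a|\le\omega\quad\Longrightarrow\quad\min_ah_a\ge-L .
\end{equation}
Indeed, for small $\omega$ the hypotheses give $\hat h_a\le L'+1$ for all $a$. The linear relation then gives $\hat h_a\ge-CL'$, and so $h_a\ge-CL'-1$.

\emph{Step 4: conclusion.} For points $z$ at time $-\frac12$, put
\[
\mathfrak e(z)=\int_{-4}^{-1}\int\big(|\nabla^2y|^2+\iota|Rc|^2\big)d\nu_z\,dt .
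\]
By \eqref{gram}, the bound $|dy^a|\le2$, and (F4), we have $\mathfrak e\le C$ everywhere. Also $e_{x_0}[1,4]\le4\int\mathfrak e\,d\nu_0$. By \eqref{implication}, $M$ is the union of three sets.

On $\{\min_ah_a\ge-L\}$, we have $u_0\le\psi_a/\chi(-L)$ for every $a$. By \eqref{span}, \eqref{super} and \eqref{pair}, this set contributes at most $C(L)\cQ$ to $\int\mathfrak e\,d\nu_0$.

The set $\{\max_a|\zeta_a|>\omega\}$ contributes at most $C\omega^{-2}\cQ$, by \eqref{zeta}.

The set $\{\max_ah_a>L'\}$ contributes at most $e^{-L'}\sum_a\int\mathfrak e\,d\nu_a\le2e^{-L'}\sum_ae_{x_a}[\frac14,16]$.

Choose $L'$ with $8e^{-L'}\le\eta$. Then choose $l$ so large that the total coefficient of $e_J$ is at most $\eta$.
\end{proof}

\section{Covering the Quantitative Strata}

The constants $\gamma,\Gamma,\epsilon_1$ are now fixed. Let $\kappa\le\gamma'$ and $\Lambda$ be given by Proposition \ref{sharp} with $\eta=\frac12(\log_4\Gamma+6n)^{-1}$. We will choose $\rho$, then $\mu$, and finally $\delta\le\mu$, each small in terms of the previous constants. All scales in this section, and the numbers $\gamma,\rho,\delta$, are powers of $2$.

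Let $E\subseteq\bB$, and let $x\mapsto r_x$ be a function on $E$, with positive infimum, such that $x\in\cS^{\epsilon,k}_{\delta r_x,\epsilon}$. We consider three situations.
\begin{itemize}
\item[(A)] $r_x\equiv r_0\le\delta$, and either $E$ lies in one time slice or $k\ge n-3$.
\item[(B)] $k=n-2$, $\epsilon=\epsilon_0$, and $E$ lies in one time slice.
\item[(C)] $r_x\equiv r_0\le\delta$.
\end{itemize}
Put $\mathcal L=1$ in (A) and (B), and $\mathcal L=|\log r_0|$ in (C).

A \emph{piece} is a pair $(A,s)$ with $A\subseteq E$, $s\le\delta$ and $\operatorname{diam}A\le\gamma s$. It has \emph{level $W$} if $\cW_x(s^2/\delta)\ge W$ on $A$. It is \emph{final} if $s\le r_x$ on $A$. Subsets of a piece, taken with smaller scales, keep its level.

Fix a piece $(A,s)$ of level $W$. For $r\le s$, put
\[
F_r=\{x\in A:\ r_x\le r,\ \cW_x(\delta r^2)\le W+\delta\}.
\]
Points of $F_r$ are $(\delta,r')$-pinched and $(\delta,r')$-singular for all $r'\in[r,s]$. Call $x\in F_r$ \emph{thick at scale $r$} if $F_r\cap\bar B(x,\gamma r)$ contains more than $\rho^{1/2-k}$ points at mutual distance at least $\rho r$. Otherwise call it \emph{thin}.

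If no point is thick at scale $s$, put $N_r=\emptyset$ for all $r$. Otherwise, Proposition \ref{thick}(a) gives a chart which is $\eta''$-good on $[s^2/2,s^2/\eta'']$ at all points of $A$, where $\eta''=\min\{\mu,\eta'(\mu)\}$. We take it of type $0$ if $E$ lies in one time slice. Define
\[
N_r=\{x\in F_r:\ x\text{ is thick at every scale in }[r,s],\ e_x[r^2,s^2]\le\epsilon_1/4\}.
\]
The sets $F_r$ and $N_r$ decrease as $r$ decreases, and are eventually empty. By \eqref{gram}, the chart is $\epsilon_1$-good on $[r^2,s^2/\eta'']$ at each point of $N_r$. So Proposition \ref{inj} is available for $x\in N_r$ and any $x'\in A$ with $d(x,x')\ge C_1r$, where $C_1=\epsilon_1^{-1/2}$, provided (I) or (II) holds.

Write $e(x,r)=e_x[r^2,4r^2]$. By Proposition \ref{thick}(b),
\begin{equation}\label{perscale}
e(x,r)\le\mu\qquad\text{if }x\in N_{2r}\cap F_r\text{ is thick at scale }r .
\end{equation}
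In particular, $e(x,r')\le\mu$ for $x\in N_r$ and $r\le r'\le s$.

\begin{lem}\label{packing}
Let $x_i\in N_{r_i}$ be finitely many points with $d(x_i,x_j)\ge\frac\gamma2\max\{r_i,r_j\}$ for $i\ne j$. Then
\[
\sum_ir_i^k\le Cs^k,\qquad\sum_ir_i^k\,e_{x_i}[r_i^2,s^2]\le C\mu s^k,
\]
where $C$ is independent of $\rho,\mu,\delta$.
\end{lem}

\begin{proof}
If $d(x_i,x_j)<C_1\min\{r_i,r_j\}$, then $r_i$ and $r_j$ are comparable. By (F1), we may split the family into boundedly many subfamilies in which this never happens, and treat one of them. Both points of any pair are pinched and singular at the scale of their distance. Proposition \ref{inj}, based at the point with the smaller radius, gives
\begin{equation}\label{bilip}
|\Phi(x_i)-\Phi(x_j)|\ge\epsilon_1d(x_i,x_j)\ge4c\max\{r_i,r_j\},\qquad c:=\epsilon_1\gamma/8 .
\end{equation}
The balls $B_i=B(\Phi(x_i),cr_i)\subset\bP$ are therefore disjoint, and they lie in a ball of radius $Cs$. This proves the first estimate.

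For $p\in\bP$, put
\[
\varrho(p)=\min_i\max\{|p-\Phi(x_i)|,\,cr_i\},
\]
and let $x_p$ be the first $x_i$ attaining the minimum. The function $\varrho$ is $1$-Lipschitz. On $B_i$ we have $\varrho=cr_i$ and $x_p=x_i$. Put $\kappa'=c\kappa/4$, and define
\[
\mathcal D=\{(p,r):\ \varrho(p)\le\kappa'r,\ r\le s\},\qquad\mathcal I=\int_{\mathcal D}e(x_p,r),
\]
using Lebesgue measure in $p$ and counting measure in $r$. Then $\mathcal I<\infty$, the relevant $p$ lie in a ball of radius $Cs$, and $e(x_p,r)\le\mu$ on $\mathcal D$.

Let $p_a=p+r\cdot\xi_a$. Call $(p,r)\in\mathcal D$ \emph{interior} if $r\le s/\Lambda$ and $(p_a,r/2)\in\mathcal D$ for every $a$. The pairs with $r>s/\Lambda$ have measure at most $Cs^k$. For any other noninterior pair, there is $a$ with
\[
\kappa'r/2<\varrho(p_a)\le\varrho(p)+r\le2r .
\]
For a given point $p_a$, this allows only boundedly many $r$. Since Lebesgue measure is translation invariant, the noninterior pairs have total measure at most $Cs^k$. They contribute at most $C\mu s^k$ to $\mathcal I$.

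At an interior pair, Proposition \ref{sharp} applies at scale $r$ to $x_p$ and the points $x_{p_a}$. Indeed, these points lie in $N_{\kappa r/4}$, and
\[
|\Phi(x_{p_a})-\Phi(x_p)-r\cdot\xi_a|\le\kappa r .
\]
Hence $d(x_p,x_{p_a})\le\gamma r$ by \eqref{bilip}. The energy hypothesis holds because $C\mu|\log\kappa|\le\kappa$.

Integrate the conclusion of Proposition \ref{sharp} over the interior pairs. For a fixed point $x_p$, the entropy drops over all scales sum to at most $C\delta$. The energy terms on the right consist of $\log_4\Gamma$ terms $e(x_p,r')$ and at most $6n$ terms $e(x_{p_a},r')$. In each term, $r'/r$ is fixed and the pair $(p,r')$ or $(p_a,r')$ belongs to $\mathcal D$. By translation invariance, each of these terms integrates to at most $\mathcal I$. Therefore
\[
\mathcal I\le C(\mu+\delta)s^k+\tfrac12\mathcal I,\qquad\text{and so}\qquad\mathcal I\le C\mu s^k .
\]
Finally, for $p\in B_i$, all but boundedly many scales $r\in[r_i,s]$ satisfy $(p,r)\in\mathcal D$. Thus $\sum r_i^ke_{x_i}[r_i^2,s^2]\le C\mathcal I+C\mu\sum r_i^k$.
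\end{proof}

\begin{prop}\label{step}
The set $A$ is covered by finitely many pieces $(A_i,s_i)$, with $A_i\subseteq A$ and $s_i\le s$, which form two families. The first family satisfies $\sum s_i^k\le2^{-n}s^k$. The second satisfies $\sum s_i^k\le C\mathcal Ls^k$, and each of its pieces is final or has level $W+\delta$. If $r_x\equiv r_0\le s$, then all $s_i\ge\delta r_0/2$.
\end{prop}

\begin{proof}
For $x\in A$, let $\bar r(x)$ be the largest scale $r\le s$ with $x\notin N_r$. Put $x$ in class 1 if it lies in $F_{\bar r(x)}$ and is thin at that scale. Put it in class 2 if it lies in $F_{\bar r(x)}$ and is thick at that scale. Put it in class 3 if $x\notin F_{\bar r(x)}$.

In each of the classes 1 and 2, select points $x_i$ greedily, largest $\bar r$ first, and write $\bar r_i=\bar r(x_i)$. We obtain $d(x_i,x_j)\ge\gamma\max\{\bar r_i,\bar r_j\}$, and every point $x$ of the class lies in some $\bar B(x_i,\gamma\bar r_i)$ with $\bar r(x)\le\bar r_i$. If some $\bar r_i=s$, that one point suffices. Otherwise $x_i\in N_{2\bar r_i}$, and Lemma \ref{packing} applies.

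\emph{Class 1.} We have $\sum\bar r_i^k\le Cs^k$. The points assigned to $x_i$ belong to $F_{\bar r_i}$. By thinness, they are covered by $\rho^{1/2-k}$ pieces of scale $2\rho\bar r_i/\gamma$. The total content is at most $C\rho^{1/2}s^k$, which is at most $2^{-n-1}s^k$ for small $\rho$.

\emph{Class 2.} Here $\bar r_i<s$ and $e_{x_i}[\bar r_i^2,s^2]>\epsilon_1/4$. By \eqref{perscale}, $e_{x_i}[4\bar r_i^2,s^2]\ge\epsilon_1/8$. Lemma \ref{packing} gives $\sum(2\bar r_i)^k\le C\mu s^k$, which is at most $2^{-n-1}s^k$ for small $\mu$. We use pieces of scale $2\bar r_i$. Together with the pieces from class 1, they form the first family.

\emph{Class 3.} Let $r(x)$ be the largest scale $r\le s$ with $\dist(x,N_r)>C_1r$. Then $r(x)\le\bar r(x)$, so $x\notin F_{r(x)}$. Let $A_r$ be the set of points in class 3 with $r(x)=r$. Each of them has $r_x>r$ or $\cW_x(\delta r^2)>W+\delta$. Let $A_r'$ be a maximal $C_2r$-separated subset of $A_r$, where $C_2$ is a large constant. By (F1), $A_r$ is covered by $C\,\#A_r'$ pieces of scale $\delta r$, each of which is final or of level $W+\delta$. It remains to prove
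\begin{equation}\label{holes}
\sum_r\#A_r'\cdot r^k\le C\mathcal Ls^k .
\end{equation}

The term $r=s$ is harmless. For $r<s$, each $x'\in A_r'$ lies within $3C_1r$ of a point of $N_{2r}$. For large $C_2$, Proposition \ref{inj} separates the images of these nearby points by $\epsilon_1C_2r/2$. Hence the balls $B(\Phi(x'),\epsilon_1r/2)$, $x'\in A_r'$, are disjoint. So each term in \eqref{holes} is at most $Cs^k$. If $r_x\equiv r_0\le s$, only scales $r\ge r_0/2$ occur, while if $r_0>s$ only $r=s$ occurs. This proves \eqref{holes} in situation (C), and also the lower bound on the $s_i$.

In situations (A) and (B), Proposition \ref{inj} applies to each $x'\in A_r$ and \emph{every} $x\in N_r$. We use (I) in situation (A), where $r\ge r_0$ whenever $N_r\neq\emptyset$, and (II) in situation (B). Thus every $p\in B(\Phi(x'),\epsilon_1r/2)$ satisfies
\[
\dist(p,\Phi(N_r))\ge\epsilon_1r/2,\qquad\dist(p,\Phi(N_{2r}))\le Cr .
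\]
The sets $N_r$ are nested, so a given $p$ satisfies both inequalities for only boundedly many $r$. The balls therefore have bounded overlap across all scales, and \eqref{holes} follows by comparing volumes.
\end{proof}

\begin{cor}\label{final}
The set $E$ is covered by final pieces with $\sum s_i^k\le(C\mathcal L)^C$. In situations (A) and (C), their scales lie in $[\delta r_0/2,r_0]$.
\end{cor}

\begin{proof}
By (F1), $E$ is covered by $C$ pieces of scale $\delta$ and level $-C$. Apply Proposition \ref{step} repeatedly to the nonfinal pieces of the first family. Their scales decrease, so the process ends, and their contents form a geometric series. A piece of level $W$ and scale $s$ is thereby covered by pieces which are final or of level $W+\delta$, with total content at most $C\mathcal Ls^k$. Since $\cW\le0$, this can be repeated at most $C/\delta$ times.
\end{proof}

\begin{rem}\label{logrem}
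The logarithm arises only from points $x'$ in class 3 which lie strictly in the future of a chart of type $0$. A shrinking soliton gives no direct information about the flow after its singular time, and we cannot exclude that new singularities appear at many scales afterwards. For $k\ge n-3$, Step 1 of Proposition \ref{inj} shows that there are no such future points.
\end{rem}

\section{Rectifiability and Curvature Estimates}

\begin{proof}[Proof of Theorem \ref{thm2}]
By (F1), we may assume $r\le\delta^2/2$. Apply Corollary \ref{final} to the set in question, with $r_0\in[r/\delta,2r/\delta]$. Each final piece has scale comparable to $r$, so there are at most $(C\mathcal L)^Cr^{-k}$ of them, and each is covered by $C$ balls of radius $r$. The K\"ahler statement follows from Proposition \ref{known}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $k=n-2$ and $\epsilon=\epsilon_0$. By Proposition \ref{known}(b), a point with $r_{Rm}\le r$ lies in $\cS^{\epsilon_0,n-2}_{r/\epsilon_0,\epsilon_0}$, provided $r<\epsilon_0^2$. A $d$-ball of radius $r$ has spacetime volume at most $Cr^{n+2}$, so the second estimate follows from Theorem \ref{thm2}(b).

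For the first, use situation (B), with $E=\{r_{Rm}<\epsilon_0^2\}\cap\bB\cap M_t$ and $r_x=r_{Rm}(x)/(\epsilon_0\delta)$. A final piece of scale $s_i$ has volume at most $Cs_i^n$, and $r_{Rm}\ge cs_i$ on it. So
\[
\int_Er_{Rm}^{-2}\,dg_t\le C\sum_is_i^{n-2}\le C .
\]
The complement of $E$ contributes at most $C$.

Finally, on a closed flow on $[0,T)$, the entropy is bounded below by \cite{Per}. Fix a small $r>0$ and a time $t_0$ with $0<T-t_0\ll r^2$. For $t\in(t_0,T)$, two points of $M_t$ whose $H_n$-centers at time $t_0$ are $r/2$-close have $d$-distance less than $r$. So $M_t$ is covered by a bounded number of $d$-balls of radius $r$. Apply the first estimate to each, after rescaling.
\end{proof}

We now turn to $\cX$. As in \cite{Bam3,HJ}, $\cS^k=\bigcup_\epsilon\widehat\cS^{\epsilon,k}_{0,\epsilon}$. A point belongs to $\widehat\cS^{\epsilon,k}_{0,\epsilon}$ if it is not weakly $(k+1,\epsilon,r)$-symmetric for any $r<\epsilon$. Weak symmetry means that the rescaled flow based at the point is $\epsilon$-close, in $\mathbb F$-distance and in entropy, to a smooth flow based at an almost symmetric point; see \cite[Definition 20.1]{Bam3}.

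Every $x\in\cX_{<0}$ is a limit of points $x_i$ in the smooth flows, and the flows based at $x_i$ converge to the flow based at $x$ \cite[Theorems 6.40, 6.45]{Bam2}. Times, $d$-distances and Nash entropies converge, the last by \cite[Theorem 15.45]{Bam3}. Together with \cite[Proposition 12.1]{Bam3}, this has the following consequence, for a suitable $\epsilon'(\epsilon,Y)>0$. If $x_i$ is $(k,\epsilon',r_i)$-symmetric and $r_i\to r>0$, then $x$ is weakly $(k,\epsilon,r)$-symmetric. In particular, if $x\in\widehat\cS^{\epsilon,k}_{0,\epsilon}$ and $r>0$, then $x_i\in\cS^{\epsilon',k}_{r,\epsilon'}$ for large $i$.

\begin{proof}[Proof of Theorem \ref{thm1}]
By separability and rescaling, we may work in a neighborhood whose points are limits of points in balls $\bB$ satisfying \eqref{standing}. Fix $\epsilon$ and $\eta>0$. Take the constants of Section 5 for $\epsilon'$, with $\delta$ also small in terms of $\eta$.

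The Nash entropy at each point has a limit as $\tau\to0$. So $\widehat\cS^{\epsilon,k}_{0,\epsilon}$ is a countable union of sets $\Sigma$ for which there are $W$ and $s\le\delta^2$ with
\begin{equation}\label{Kset}
\operatorname{diam}\Sigma\le\gamma s/2,\qquad W+\delta/4\le\cN_x(\tau)\le W+\delta/2\quad\text{for }x\in\Sigma,\ \tau\le s^2\delta^{-3}.
\end{equation}

Fix such a $\Sigma$. Choose increasing finite subsets $\Sigma_l$ with dense union, and scales $r_l\to0$. Approximate $\Sigma_l$ by a finite set $A_l$ in a smooth flow far along the sequence, with errors in distances and times tending to zero. On smooth flows,
\[
(1-\delta^2)^{-1}\cN(\tau/\delta^2)\le\cW(\tau)\le\cN(\tau).
\]
So we can arrange that $(A_l,s)$ is a piece of level $W$, with $r_x\equiv r_l$ and $F_r=A_l$ for all $r\in[r_l,s]$. Then class 3 in the proof of Proposition \ref{step} is exactly $N_{r_l}$. List the pieces of the first family in order of decreasing scale $s_l^j$.

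Take limits in $l$ along a nonprincipal ultrafilter, and put $s^j=\lim s_l^j$. For each $x\in\Sigma$, choose $x_l\in A_l$ approximating points of $\Sigma_l$ which converge to $x$. Let $\Sigma^\infty$ be the set of $x$ with $\lim\bar r(x_l)=0$.

If $x\notin\Sigma^\infty$, then $x_l$ lies in a piece of the first family whose scale is bounded below. The index $j$ of that piece is bounded, and so is constant along the ultrafilter. Thus $\Sigma\setminus\Sigma^\infty$ is covered by sets $\Sigma^j$ satisfying \eqref{Kset} with scale $2s^j$, and
\begin{equation}\label{contract}
\sum_j(2s^j)^k\le\tfrac14s^k .
\end{equation}

On $\Sigma^\infty$, the charts have a common type along the ultrafilter. After subtracting constants from their $y$-components, they have a limit $\Phi$. By Proposition \ref{inj},
\[
\epsilon_1d(x,x')\le|\Phi(x)-\Phi(x')|\le Cd(x,x')\qquad\text{for }x,x'\in\Sigma^\infty .
\]
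If $\iota=1$, the map $\Phi$ preserves time, so $\Sigma^\infty$ is vertical. If $\iota=0$, then \eqref{nonstatic} holds at $x_l$ and $x_l'$ at the scale $d(x,x')$. Lemmas \ref{far} and \ref{ricci} then give $|t_x-t_{x'}|\le\eta\,d^2(x,x')$ for small $\delta$, so $\Sigma^\infty$ is horizontal.

Moreover, for $x\in\Sigma^\infty$, the points $x_l$ are eventually thick at each fixed scale $r\le s$. By Proposition \ref{thick}(a) and the proof of Lemma \ref{gap}(a), $x$ is weakly $(k,\eta,r)$-symmetric for all sufficiently small $r$.

Repeat the construction on each $\Sigma^j$, and iterate. By \eqref{contract}, what remains after $q$ generations has $k$-dimensional Hausdorff content at most $C4^{-q}s^k$. So the points which never fall in a set $\Sigma^\infty$ form an $\cH^k$-null set. This proves rectifiability.

Let $\eta\to0$ along a sequence. Then $\cH^k$-almost every point of $\cS^k$ is, for every $\eta$, weakly $(k,\eta,r)$-symmetric at all small scales. Each tangent flow at such a point is a limit of smooth flows based at $(k,\eta_i,1)$-symmetric points with $\eta_i\to0$. It is therefore $k$-symmetric by \cite[Theorems 15.50, 15.69, 15.80]{Bam3}. The K\"ahler statement follows from the equality $\cS^{2j+1}=\cS^{2j}$ of \cite[Theorem 1.1]{HJ}.
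\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
Singular points are limits of points with $r_{Rm}\to0$. By Proposition \ref{known}(b) and Theorem \ref{thm2}(b), an $r$-separated subset of $\cS$ in a small ball has at most $Cr^{2-n}$ points. So $\cH^{n-2}$ is locally finite on $\cS$.

By Theorem \ref{thm1}, at almost every singular point all tangent flows are $(n-2)$-symmetric. Such a flow is the shrinking $S^2\times\R^{n-2}$ or $\mathbb{RP}^2\times\R^{n-2}$, or a static flat cone $(\R^4/H)\times\R^{n-4}$; see \cite[Section 1]{FL2}. The entropy bounds the order of the finite group $H$, so there are finitely many possibilities up to isometry. The tangent flows at a point form the cluster set of a continuous precompact path of rescalings. This set is connected, and hence consists of one flow.
\end{proof}

\end{document}
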